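\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts,microtype}

\newtheorem{lem}{Lemma}
\newtheorem{propn}{Proposition}
\newtheorem{thm}{Theorem}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\im}{im}

\begin{document}
\title[The Discrete Spherical Maximal Function]{The Discrete Spherical Maximal Function:\\ Dimension four and the weak-type endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the discrete spherical maximal function on $\Z^d$ is of weak type at the critical exponent $d/(d-2)$ for every $d\geq4$, where in dimension four the squared radii divisible by $8$ are omitted. This proves the conjectured boundedness on $\ell^p(\Z^4)$ for all $p>2$, and for $d\geq5$ it strengthens Ionescu's restricted weak-type inequality.
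\end{abstract}
\maketitle

\setlength{\parskip}{3pt}

\section{Introduction}

The theorem of Magyar, Stein and Wainger \cite{MSW} is the lattice counterpart of Stein's spherical maximal theorem \cite{St}. Both theorems leave out one dimension, the one in which the critical exponent equals $2$. In the Euclidean setting this is the plane, which was treated by Bourgain \cite{B}. On the lattice it is $\Z^4$.

For $d\geq4$ and $n\in\N$ let $S_n=\{y\in\Z^d:|y|^2=n\}$. Call $n$ \emph{admissible} if $d\geq5$, or if $d=4$ and $8\nmid n$. When $d\geq5$ one has $|S_n|\asymp n^{d/2-1}$. When $d=4$ and $n$ is admissible, Jacobi's formula gives
\begin{equation}\label{jacobi}
|S_n|=8\sum_{m\mid n,\ 4\nmid m}m\ \geq\ 3n\sum_{m\mid n}\frac1m .
\end{equation}
For $f:\Z^d\to\mathbb C$ put
\[
A_nf(x)=|S_n|^{-1}\sum_{y\in S_n}f(x-y)\qquad\text{and}\qquad A_*f=\sup_{n\text{ admissible}}|A_nf| .
\]
A $2$-adic restriction is unavoidable in $\Z^4$. There $S_n=2S_{n/4}$ whenever $8\mid n$, so infinitely many spheres have only $24$ points.

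For $d\geq5$, the operator $A_*$ is bounded on $\ell^p(\Z^d)$ exactly when $p>d/(d-2)$ \cite{MSW}. Ionescu \cite{I} proved a weak-type inequality at $p=d/(d-2)$ for indicator functions, and Kesler, Lacey and Mena \cite{KLM} gave a sparse form of it, again for indicator functions. Lyall, Magyar, Newman and Woolfitt \cite{LMNW} found a direct proof of the $\ell^2$ bound. Recently Hormozi, Niksi\'nski and Wr\'obel \cite{HNW} showed that for $p\geq2$ the constant may be taken independent of $d\geq5$.

For $d=4$, Hughes conjectured that the maximal function over $n\not\equiv0\pmod 4$ is bounded on $\ell^p(\Z^4)$ for $p>2$, see \cite[Section 1.4]{H1}. Earlier work in this dimension treats sparse or lacunary sequences of radii \cite{H1,AM} and consequences of $\ell^p$-improving inequalities \cite{H2}. To our knowledge the conjecture was open for every finite $p$.

Our starting point is the idea of \cite{LMNW} that one gains at a single dyadic scale after removing the frequencies near rationals with small denominators. A sharper form of this gain yields the endpoint for $d\geq5$. For $d=4$ there is no gain in $\ell^2$, because of the point mass, and we prove an inverse theorem which says that point masses are the only obstruction. We use Jutila's circle method \cite{J} with factorable moduli, a device that we take from Munshi's work on shifted convolution sums \cite{Mu}, to show that a nearly extremal choice of radii $n(x)$ satisfies many congruences. These force $n(x)$ to agree with a quadratic polynomial on a dense set, and quadratic polynomials can be handled with Gauss and Kloosterman sums.

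We prove the following.

\begin{thm}\label{Thm1}
Let $d\geq4$ and $p_d=d/(d-2)$. Then for all $f\in\ell^{p_d}(\Z^d)$ and $\alpha>0$,
\[
|\{x\in\Z^d:A_*f(x)>\alpha\}|\leq C_d\,\alpha^{-p_d}\|f\|_{p_d}^{p_d}.
\]
In particular, on $\Z^4$ the operator $A_*$ is of weak type $(2,2)$, and it is bounded on $\ell^p(\Z^4)$ if and only if $p>2$.
\end{thm}

The bounds for $p>p_d$ follow by interpolation with $\ell^\infty$. In the other direction, $\|A_*\delta_0\|_p^p=\sum_n|S_n|^{1-p}$, summed over admissible $n$. This diverges for $p\leq p_d$, by convexity and the bound $\sum_{n\leq X}|S_n|=O(X^{d/2})$. So the exponent cannot be lowered, and weak type cannot be replaced by strong type. By contrast, the Euclidean spherical maximal function is not of weak type at its critical exponent. We do not address the dependence of $C_d$ on $d$, or the case $d=3$.

\section{Two estimates at a single dyadic scale}\label{KeySec}

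Write $e(t)=e^{2\pi it}$ and $\widehat f(\xi)=\sum_xf(x)e(-x\cdot\xi)$. A tilde denotes the Euclidean Fourier transform. Constants implied by $\ll$ and $O(\cdot)$ may depend on $d$ and on any Lebesgue exponent involved. We may assume throughout that $f$ has finite support. The parameters $R$ and $H$ range over $1,2,4,\dots$, and $n\sim R^2$ means $R^2\leq n<4R^2$.

For $\omega\in\Q^d/\Z^d$ let $\den\omega$ be the least $r\geq1$ with $r\omega=0$. Fix a smooth $\psi\geq0$ of integral $1$ supported in the unit ball, and write $\psi_L=L^{-d}\psi(\cdot/L)$. Set
\[
\eta=\frac1{100d},\qquad \kappa=\frac\eta6,\qquad L=R^{1-2\eta},\qquad \Omega_R=\{\omega:\den\omega\leq R^\eta\},
\]
and define
\[
P_R(y)=\psi_L(y)\sum_{\omega\in\Omega_R}e(\omega\cdot y),\qquad y\in\Z^d.
\]
This kernel is supported in $|y|\leq R$. By Poisson summation $\widehat P_R(\xi)=\sum_{\omega\in\Omega_R+\Z^d}\widetilde\psi(L(\xi-\omega))$. The set $\Omega_R$ is $R^{-2\eta}$-separated and has at most $R^{(d+1)\eta}$ elements. Hence $\|\widehat P_R\|_\infty\ll1$, $\|P_R\|_2\ll R^{-1}$, and
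\begin{equation}\label{Pnear}
|1-\widehat P_R(\omega+\beta)|\ll R^{-\eta}\qquad\text{if }\omega\in\Omega_R\text{ and }|\beta|\ll R^{\eta-1}.
\end{equation}

Let $\sigma_n$ be the indicator function of $S_n$. Both of our estimates concern the operator
\[
E_Rf=R^{2-d}\sup_{n\sim R^2}|\sigma_n*(f-P_R*f)|.
\]

\begin{propn}\label{Prop1}
Let $d\geq4$. There are sublinear operators $T_{R,H}$, $1\leq H\leq2R$, such that $E_Rf\leq\sum_HT_{R,H}f$ and
\[
\|T_{R,H}f\|_1\ll(R/H)^2\|f\|_1,\qquad \|T_{R,H}f\|_2\ll H^{-\kappa}(R/H)^{2-d/2}\|f\|_2 .
\]
\end{propn}

The important feature is the factor $H^{-\kappa}$. In dimension four it gives $\|E_Rf\|_2\ll\|f\|_2$ with no logarithmic loss. The next proposition improves on this unless a single value of $f$ nearly accounts for the size of the average.

\begin{propn}\label{Prop2}
Let $d=4$. There is an absolute constant $\theta>0$ such that for all $\alpha>0$,
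\[
\alpha^2\,|\{E_Rf>\alpha\}|\ll\Bigl(\frac{\|f\|_\infty}{\alpha R^2}\Bigr)^{\theta}\|f\|_2^2 .
\]
\end{propn}

We deduce Theorem \ref{Thm1} in Section \ref{ThmProof} and prove the propositions in Sections \ref{Prop1Proof} and \ref{Prop2Proof}. Applied to indicator functions, Proposition \ref{Prop2} is a restricted weak-type bound at the exponent $2+\theta$ that decays like a power of $R$. Interpolating it with the $\ell^2$ bound gives an arithmetic analogue of the decay estimate behind the circular maximal theorem.

\begin{thm}\label{Thm2}
If $d=4$ and $2<p<2+\theta$, then $\|E_Rf\|_p\ll R^{-c_p}\|f\|_p$ for some $c_p>0$.
\end{thm}

\section{Proof of Theorem \ref{Thm1}}\label{ThmProof}

Since $|S_n|\gg n^{d/2-1}$ for admissible $n$, we have
\begin{equation}\label{split}
A_*f\ll A^\flat f+\sup_RE_Rf,\qquad\text{where}\quad A^\flat f=\sup_R\ \sup_{n\sim R^2\text{ admissible}}|A_n(P_R*f)| .
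\end{equation}

\subsection{The frequencies near $\Omega_R$}

The first term in \eqref{split} obeys a strong-type bound at the endpoint.

\begin{lem}\label{major}
If $d\geq4$, then $\|A^\flat f\|_{p_d}\ll\|f\|_{p_d}$.
\end{lem}

A star on a sum or an average restricts it to reduced residues, and $\Z_q=\Z/q\Z$. For $\omega\in q^{-1}\Z^d$ put
\[
G(a/q,\omega)=q^{-d}\sum_{y\in\Z_q^d}e\Bigl(\frac{a|y|^2}q-\omega\cdot y\Bigr),\qquad K_q(n,\omega)=\sideset{}{^*}\sum_{a\,(q)}e(-an/q)\,G(a/q,\omega).
\]
Recall that $|G(a/q,\omega)|\ll q^{-d/2}$ when $(a,q)=1$. Let $\mu_n$ be the uniform probability measure on the Euclidean sphere of radius $\sqrt n$. We use two results of Magyar \cite[Lemma 1 and (1.13)]{M}, see also \cite[Section 2]{H1}. For $d\geq4$ and $\epsilon>0$, uniformly in $\xi$,
\begin{equation}\label{magyar}
n^{1-d/2}\widehat\sigma_n(\xi)=\gamma_d\sum_{q\leq\sqrt n}\ \sum_{\omega\in q^{-1}\Z^d}K_q(n,\omega)\Psi(q(\xi-\omega))\widetilde\mu_n(\xi-\omega)+O_\epsilon(n^{\frac{3-d}4+\epsilon}).
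\end{equation}
Here $\gamma_d>0$, and $\Psi$ is a smooth function supported in $[-\frac14,\frac14]^d$ and equal to $1$ on $[-\frac18,\frac18]^d$. Moreover, if $q=2^jq_0$ with $q_0$ odd, then
\begin{equation}\label{weil}
|K_q(n,\omega)|\ll_\epsilon q^{-(d-1)/2+\epsilon}\,2^{j/2}(q_0,n)^{1/2}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{major}]
Let $n\sim R^2$ be admissible. Apply \eqref{magyar} at $\xi=\omega+\beta$, where $r=\den\omega\leq R^\eta$ and $|\beta|\leq R^{-9/10}$. By \eqref{weil} and the divisor bound, the terms with $q>R^{1/2}$ contribute
\[
\ll R^{-1/8}\sum_qq^{-9/8}2^{j/2}(q_0,n)^{1/2}\ll R^{-1/10}.
\]
If $q\leq R^{1/2}$ and $r\nmid q$, then for large $R$ the point $\xi$ is at distance $\gg R^{-3/5}$ from $q^{-1}\Z^d$. Since $|\widetilde\mu_n(\zeta)|\ll(R|\zeta|)^{-3/2}$, these terms also contribute $O(R^{-1/10})$. Thus
\[
n^{1-d/2}\widehat\sigma_n(\omega+\beta)=\gamma_d\,\widetilde\mu_n(\beta)\sum_{q\leq R^{1/2},\ r\mid q}K_q(n,\omega)+O(R^{-1/10}).
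\]
Let $\mathcal D_r$ be the set of multiples of $r$ all of whose prime factors divide $2r$. Each multiple of $r$ factors uniquely as $qq'$ with $q\in\mathcal D_r$ and $(q',2r)=1$, and then $K_{qq'}(n,\omega)=K_q(n,\omega)K_{q'}(n,0)$ by the Chinese remainder theorem. Insert these facts into the identity
\[
\sigma_n*P_R(y)=\sum_{\omega\in\Omega_R}e(\omega\cdot y)\int_{\R^d}\widehat\sigma_n(\omega+\beta)\widetilde\psi(L\beta)e(\beta\cdot y)\,d\beta ,
\]
in which the range $|\beta|>R^{-9/10}$ is negligible. With $\mu_n^L=\psi_L*\mu_n$ and $\Gamma_{a/q,r}(y)=\sum_{\den\omega=r}G(a/q,\omega)e(\omega\cdot y)$, we find that $n^{1-d/2}\sigma_n*P_R$ equals
\begin{equation}\label{kernel}
\gamma_d\sum_{r\leq R^\eta}\ \sum_{\substack{q\in\mathcal D_r,\ (q',2r)=1\\ qq'\leq R^{1/2}}}K_{q'}(n,0)\sideset{}{^*}\sum_{a\,(q)}e(-an/q)\,\Gamma_{a/q,r}\,\mu_n^L
\end{equation}
up to an error $O(R^{-1/10}|\Omega_R|L^{-d})=O(R^{-d-1/20})$. Both functions vanish for $|y|>3R$.

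The sum over $q'$ is absorbed by the normalization of $A_n$, because
\begin{equation}\label{series}
\sum_{q'\text{ odd}}|K_{q'}(n,0)|\ll n^{1-d/2}|S_n| .
\end{equation}
For $d\geq5$ both sides are comparable to $1$. For $d=4$ we have $K_{q'}(n,0)=q'^{-2}c_{q'}(n)$, where $c_q(n)=\sum^*_{a\,(q)}e(an/q)$ satisfies $|c_q(n)|\leq\sum_{m\mid(q,n)}m$. The left side is therefore $\ll\sum_{m\mid n}1/m$, and \eqref{jacobi} applies.

We next factor $\Gamma_{a/q,r}\mu_n^L$, in the manner of \cite{MSW}. Define
\[
\mathcal M_rg=\sup_{R^\eta\geq r}\ \sup_{n\sim R^2}|(r^d\mu_n^L1_{r\Z^d})*g| .
\]
This operator acts separately on the cosets of $r\Z^d$. Extend $|g|$ from one coset to $\R^d$ so that it is constant on the cubes $x+[0,r)^d$. Since $r\leq L$, the value $\mathcal M_rg(x)$ is at most a constant times the Hardy--Littlewood maximal function of the Euclidean spherical maximal function of this extension, evaluated anywhere in $x+[0,r)^d$. The spherical maximal function is bounded on $L^p(\R^d)$ for $p>d/(d-1)$ \cite{St}. So $\mathcal M_r$ is bounded on $\ell^p$ for these $p$, uniformly in $r$.

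Take a Schwartz function $\chi$ with $1_{[-1/2,1/2]^d}\leq\widetilde\chi\leq1_{[-1,1]^d}$. Put $\rho=10r^2$, $\chi_\rho=\rho^{-d}\chi(\cdot/\rho)$ and $\Theta_{a/q,r}=\Gamma_{a/q,r}\chi_\rho$. For $r\leq R^\eta$ and every $A>0$,
\[
r^d\sum_{z\in r\Z^d}\mu_n^L(z)\chi_\rho(y-z)=\mu_n^L(y)+O_A((R+|y|)^{-A}).
\]
For $|y|>4R$ this follows from the decay of $\chi$. For $|y|\leq4R$ it follows from Poisson summation, since the Fourier transform of $\mu_n^L$ decays rapidly at scale $1/L$ and $L/\rho\gg R^{1/2}$. As $\Gamma_{a/q,r}$ has period $r$, we may therefore replace $\Gamma_{a/q,r}\mu_n^L$ in \eqref{kernel} by $(r^d\mu_n^L1_{r\Z^d})*\Theta_{a/q,r}$. All the errors, summed over $R$, are dominated by a single kernel $\mathcal E\in\ell^1$. Using \eqref{series} we obtain
\[
A^\flat f\ll\mathcal E*|f|+\sum_{r\geq1}\mathcal N_rf,\qquad \mathcal N_rf=\sum_{q\in\mathcal D_r}\ \sideset{}{^*}\sum_{a\,(q)}\mathcal M_r(\Theta_{a/q,r}*f).
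\]

The multiplier $\widehat\Theta_{a/q,r}$ is $O(q^{-d/2})$. It is supported on the set $\mathcal U_r$ of points within $1/\rho$, in the maximum norm, of a rational point with denominator $r$. Also $\|\Theta_{a/q,r}\|_1$ is at most a constant times the mean of $|\Gamma_{a/q,r}|$ over a period, which is $O((r/q)^{d/2})$ by Cauchy--Schwarz and Parseval. So convolution with $\Theta_{a/q,r}$ has norm $O(q^{-d/2}r^{d/p-d/2})$ on $\ell^p$ for $1\leq p\leq2$. Since $\sum_{q\in\mathcal D_r}q^{1-d/2}\ll r^{1-d/2}\log2r$, it follows that
\[
\Bigl\|\sum_{2^j\leq r<2^{j+1}}\mathcal N_rf\Bigr\|_p\ll(j+1)\,2^{j(2-d+d/p)}\|f\|_p,\qquad \frac d{d-1}<p\leq2 .
\]
When $p=2$ there is a further factor $2^{-j/2}$, by Cauchy--Schwarz, because $\mathcal N_rf$ depends only on $\widehat f\,1_{\mathcal U_r}$ and the sets $\mathcal U_r$ with $2^j\leq r<2^{j+1}$ are disjoint. The exponent $2-d+d/p$ vanishes at $p_d\in(\frac d{d-1},2]$. We therefore get exponential decay in $j$ on $\ell^{p_d}$, directly if $d=4$ and by interpolation if $d\geq5$.
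\end{proof}

It remains to show that $\sup_RE_R$ is of weak type $(p_d,p_d)$. By homogeneity it is enough to consider the level $\alpha=1$.

\subsection{Proof that Proposition \ref{Prop1} implies Theorem \ref{Thm1} for $d\geq5$}

Fix $H$, write $Y=R/H$, and at scale $R$ split $f$ at the height $Y^{d-2}H^{2\kappa}$. Apply the $\ell^1$ bound to the large part and the $\ell^2$ bound to the small part. This gives
\begin{align*}
|\{\sup_RT_{R,H}f>1\}|&\ll\sum_x\Bigl(|f(x)|\sum_{Y^{d-2}H^{2\kappa}<|f(x)|}Y^2+\frac{|f(x)|^2}{H^{2\kappa}}\sum_{Y^{d-2}H^{2\kappa}\geq|f(x)|}Y^{4-d}\Bigr)\\
&\ll H^{-4\kappa/(d-2)}\sum_x|f(x)|^{p_d},
\end{align*}
since both inner sums are geometric. As $\ell^{p_d,\infty}$ is normable, we can sum over $H$.\qed

\subsection{Proof that Propositions \ref{Prop1} and \ref{Prop2} imply Theorem \ref{Thm1} for $d=4$}

At scale $R$ write $f=f^R+\sum_{j\geq0}f_{R,j}$. Here $f^R$ is the part of $f$ where $|f|>R^2$, and $f_{R,j}$ is the part where $4^{-j-1}R^2<|f|\leq4^{-j}R^2$. The $\ell^1$ bound in Proposition \ref{Prop1} gives
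\[
\sum_R|\{E_Rf^R>\tfrac12\}|\ll\sum_x|f(x)|\sum_{R^2<|f(x)|}R^2\ll\|f\|_2^2 .
\]
Let $\alpha_j=\frac14(j+1)^{-2}$, so that $\sum_j\alpha_j<\frac12$. For fixed $j$ the functions $f_{R,j}$ have disjoint supports. Hence Proposition \ref{Prop2} gives
\[
\sum_{j\geq0}\sum_R|\{E_Rf_{R,j}>\alpha_j\}|\ll\sum_{j\geq0}\alpha_j^{-2-\theta}4^{-j\theta}\sum_R\|f_{R,j}\|_2^2\ll\|f\|_2^2 .
\]
The sets in these two displays cover $\{\sup_RE_Rf>1\}$.\qed

\section{Proof of Proposition \ref{Prop1}}\label{Prop1Proof}

Put $F=f-P_R*f$. Fix $\chi_0\in C_c^\infty(\R^d)$ equal to $1$ on $[-7,7]^d$, and let $s_t(y)=\chi_0(y/R)e(t|y|^2)$. Then $\sigma_n=\int_\T s_t\,e(-nt)\,dt$ for $n\sim R^2$.

By Dirichlet's theorem each $t\in\T$ can be written as $a/q+\tau$ with $(a,q)=1$, $q\leq R$ and $|\tau|\leq1/(qR)$. We make a measurable choice, and partition $\T$ into the sets
\[
I_H=\{t:\ R/H<q(1+R^2|\tau|)\leq2R/H\},\qquad 1\leq H\leq2R .
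\]
Only $q\leq Y:=2R/H$ occur in $I_H$, and each accounts for a set of measure at most $4/(HR)$. In particular $|I_H|\ll H^{-2}$. Define
\[
T_{R,H}f=R^{2-d}\int_{I_H}|s_t*F|\,dt .
\]
Clearly $E_Rf\leq\sum_HT_{R,H}f$. The kernel $s_t-P_R*s_t$ is supported on $O(R^d)$ points and has $\ell^2$ norm $O(R^{d/2})$, so it has $\ell^1$ norm $O(R^d)$. This proves the $\ell^1$ bound. By Cauchy--Schwarz in $t$, the $\ell^2$ bound will follow from
\begin{equation}\label{meansq}
\int_{I_H}\|s_t*F\|_2^2\,dt\ll(RH)^dH^{-2-2\kappa}\|f\|_2^2 .
\end{equation}

To prove this we integrate in $t$ before taking the supremum over frequencies. Poisson summation gives
\[
\widehat s_t(\xi)=\sum_{\omega\in q^{-1}\Z^d}G(a/q,\omega)\int_{\R^d}\chi_0(y/R)\,e(\tau|y|^2-(\xi-\omega)\cdot y)\,dy .
\]
With $T=1+R^2|\tau|$, the integral is $\ll R^dT^{-d/2}(1+R|\xi-\omega|/T)^{-d-2}$, by stationary phase and integration by parts. Write $\|\cdot\|$ for the distance to the integer lattice in the maximum norm. Then
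\[
|\widehat s_t(\xi)|\ll(RH)^{d/2}(1+H\|q\xi\|)^{-1}\qquad\text{for }t\in I_H .
\]
By Plancherel's theorem, \eqref{meansq} is reduced to the bound
\begin{equation}\label{count}
|1-\widehat P_R(\xi)|^2\sum_{q\leq Y}(1+H\|q\xi\|)^{-2}\ll\delta Y,\qquad \delta=H^{-2\kappa}.
\end{equation}

We may assume that $H$ is large. Let $\vartheta=1/(\delta H)$, so that $8\vartheta\leq\delta$, and let $m$ be the number of $q\leq Y$ with $\|q\xi\|\leq\vartheta$. If $m\leq\delta Y$, then \eqref{count} is clear. Otherwise, among these values of $q$ together with $0$, two differ by some $r<1/\delta\leq R^\eta$. Hence $\xi=b/r+\beta$ with $b\in\Z^d$ and $|\beta|_\infty\leq2\vartheta/r$.

Suppose that $\beta_i\neq0$. As $q\leq Y$ runs through a residue class modulo $r$, the number $q\xi_i$ moves around $\T$ in steps of length $r|\beta_i|\leq2\vartheta$, for a total distance at most $Y|\beta_i|$. It lies in $[-\vartheta,\vartheta]$ at most $(Y|\beta_i|+2)\cdot4\vartheta/(r|\beta_i|)$ times. Summing over the classes gives
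\[
\delta Y<m\leq4\vartheta Y+8\vartheta/|\beta_i| .
\]
Therefore $|\beta|\ll\delta^{-2}R^{-1}\ll R^{\eta-1}$. Now \eqref{Pnear} gives $|1-\widehat P_R(\xi)|\ll R^{-\eta}\ll\delta$, and \eqref{count} follows.\qed

\section{Proof of Proposition \ref{Prop2}}\label{Prop2Proof}

From now on $d=4$. The value $E_Rf(x)$ depends only on the values of $f$ within distance $3R$ of $x$. After partitioning $\Z^4$ into cubes of side $R$, translating and normalizing, we may assume that $f$ is supported in $[-4R,4R]^4$, that $\|f\|_2=1$, and that the set to be estimated is
\[
X_0=\{x\in[0,R)^4\cap\Z^4:E_Rf(x)>\alpha\}\neq\emptyset .
\]
Let $\eps=\min(\frac12,\alpha|X_0|^{1/2})$. Proposition \ref{Prop1} shows that $\alpha|X_0|^{1/2}\ll\eps$. We write $U\gtrapprox V$, or $V\lessapprox U$, if $U\geq\eps^CV$ for an absolute constant $C$. It suffices to prove that
\begin{equation}\label{goal}
|X_0|\gtrapprox R^4\qquad\text{and}\qquad\|f\|_\infty\gtrapprox1 .
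\end{equation}
Indeed, these give $\|f\|_\infty/(\alpha R^2)\geq\eps^C$ for some $C$, which is the proposition with $\theta=2/C$.

Both bounds in \eqref{goal} are trivial if $R\leq\eps^{-C_0}$, since $|X_0|\geq1$ and $\|f\|_\infty\gg R^{-2}$. So we assume that $R>\eps^{-C_0}$, where the absolute constant $C_0$ is chosen last. In the lemmas below, the exponents implicit in the conclusion depend only on those in the hypotheses. The lemmas are iterated a bounded number of times, and none of the exponents that arise depends on $C_0$. Thus every quantity $\lessapprox1$ that we meet is smaller than any prescribed positive power of $R$.

The function $F=f-P_R*f$ is supported in $[-5R,5R]^4$ and has $\|F\|_2\ll1$. For $x$ in $B=[-2R,2R]^4\cap\Z^4$ and integers $|n|\leq5R^2$ put
\[
u(x,n)=R^{-2}\sum_{y:\,|x-y|^2=n}F(y)=R^{-2}\int_\T e(-nt)\,s_t*F(x)\,dt .
\]

\subsection{The circle method with prescribed moduli}

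We need a form of Jutila's approximation \cite{J} that loses no unbounded function of $R$. Let $N$ exceed a large absolute constant. Call a set of integers $\cQ\subset(NR,4NR]$ \emph{$N$-good} if $|\cQ|\geq NR/\log^3N$, and every $q\in\cQ$ has all its prime factors greater than $N^3$ and satisfies $\varphi(q)\geq(1-1/N)q$. Put
\[
\Lambda=\sum_{q\in\cQ}\varphi(q),\qquad \nu(z)=\frac1\Lambda\sum_{q\in\cQ}c_q(z),\qquad u_\cQ(x,n)=R^{-2}\sum_yF(y)\,\nu(|x-y|^2-n).
\]
We write $\E_q$ for the average over $\cQ$ with weights $\varphi(q)/\Lambda$.

\begin{lem}\label{jutila}
If $\cQ$ is $N$-good, then $\bigl\|\sup_{|n|\leq5R^2}|u(\cdot,n)-u_\cQ(\cdot,n)|\bigr\|_{\ell^2(B)}\ll N^{-\kappa/3}$.
\end{lem}

\begin{proof}
All values $z=|x-y|^2-n$ that occur satisfy $|z|\leq Z:=201R^2$. Let $\mathcal F\subset\T$ be the set of the $\Lambda$ reduced fractions with denominator in $\cQ$. Take an even Schwartz function $\Phi$ with $1_{[-1,1]}\leq\widetilde\Phi\leq1_{[-2,2]}$, and set
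\[
J(t)=\sum_{z\in\Z}\nu(z)\widetilde\Phi(z/Z)e(-zt)=\frac Z\Lambda\sum_{s\in\mathcal F+\Z}\Phi(Z(t-s)).
\]
Then
\[
u_\cQ(x,n)-u(x,n)=R^{-2}\int_\T(J(t)-1)\,e(-nt)\,s_t*F(x)\,dt .
\]
The points of $\mathcal F$ are $(4NR)^{-2}$-separated and $\Lambda\gg(NR)^2/\log^3N$, so $\|J\|_\infty\ll\log^3N$.

The function $\Pi(t)=4Z\max(0,1-4Z\|t\|)$ has integral $1$. Its Fourier coefficients are nonnegative, and are $\gg1$ for $|z|\leq2Z$. Since $\nu(0)=1$,
\[
\|J-1\|_2^2\ll\sum_{z\neq0}\nu(z)^2\,\widehat\Pi(z)=\Lambda^{-2}\sum_{s,s'\in\mathcal F}\Pi(s-s')-1 .
\]
The terms $s=s'$ contribute $4Z/\Lambda\ll1/N$. Suppose that $s\neq s'$ have denominators $q,q'$. If $(q,q')>1$, then $\|s-s'\|\geq N^3/(qq')>1/(4Z)$ and the term vanishes. For fixed coprime $q,q'$, the differences $s-s'$ are distinct multiples of $1/(qq')$. The sum of $\Pi$ over them is thus at most $qq'+4Z\leq(1+O(1/N))\varphi(q)\varphi(q')$. It follows that $\|J-1\|_2\ll N^{-1/2}$.

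By Cauchy--Schwarz and \eqref{meansq}, the norm in the lemma is
\[
\ll\sum_HH^{1-\kappa}\|J-1\|_{L^2(I_H)}\ll\sum_HH^{1-\kappa}\min(N^{-1/2},H^{-1}\log^3N)\ll N^{-\kappa/3}.\qedhere
\]
\end{proof}

For large $N\lessapprox1$ we use the following moduli. Put $K=N^5$, and let $\cQ_N$ consist of the products $kh$ in which $k\in(K,2K]$ is prime, $h\in(NR/K,2NR/K]$ has no prime factor up to $2K$, and $\sum_{p\mid h}1/p\leq1/(2N)$, the sum being over primes. By the fundamental lemma of the sieve \cite[Theorem 2.5]{HR}, an interval $(Y,2Y]$ contains $\gg Y/\log K$ integers with no prime factor up to $2K$, once $Y$ exceeds a fixed power of $K$. By Markov's inequality the last condition removes only $O(NY/K)$ of them. Hence $|\cQ_N|\gg NR/\log^2N$, and $\cQ_N$ is $N$-good.

\subsection{Large averages force congruences between radii}

\begin{lem}\label{key}
Let $X\subset B$ and $n:X\to\Z\cap[-5R^2,5R^2]$. Suppose that $g$ is supported on $X$, that $\|g\|_2\leq1$, and that
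\[
\Bigl|\sum_{x\in X}u(x,n(x))\overline{g(x)}\Bigr|\gtrapprox1 .
\]
Let $\ell\in\Z^4$ satisfy $0<|\ell|\lessapprox1$. Then there are a prime $k\lessapprox1$, a vector $v\in\Z^4$ with $|v|\lessapprox1$ and $\ell\cdot v\neq0$, and weights $0\leq\lambda_h\leq1$, such that
\begin{equation}\label{keyeq}
\Bigl|\sum_{1\leq h\leq R}\lambda_h\sum_{\substack{x,\,x+hv\in X\\ h\,\mid\,n(x+hv)-n(x)}}g(x)\overline{g(x+hv)}\,W(x,x+hv)\Bigr|\gtrapprox R .
\end{equation}
Here $|W|\leq1$, and $W(x,x')$ depends only on $x,x',n(x),n(x')$ modulo $k$.
\end{lem}

\begin{proof}
Let $\delta=\eps^C$ be the lower bound in the hypothesis. Choose $N\lessapprox1$ to be a large power of $1/\eps$, so that $N\geq|\ell|$ and the error in Lemma \ref{jutila} is at most $\delta/2$. Take $\cQ=\cQ_N$.

Each $q\in\cQ$ exceeds $10R$, so we may regard $F$, $g$ and $n$ as functions on subsets of $\Z_q^4$. Since $q$ is odd, the operator
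\[
U_{a/q}\,g(y)=q^{-2}\sum_{x\in\Z_q^4}e(-a|x-y|^2/q)\,g(x)
\]
is unitary on $\ell^2(\Z_q^4)$ when $(a,q)=1$. Replacing $u$ by $u_\cQ$ and applying Cauchy--Schwarz in $y$, we get
\[
\delta\ll N^2\,\E_q\bigl\|\E^*_{a\,(q)}U_{a/q}\bigl(g\,e(an/q)\bigr)\bigr\|_2 .
\]
Write $q=kh$ and $a/q=a_1/k+a_2/h$. On $\Z_q^4=\Z_k^4\times\Z_h^4$ we have $U_{a/q}=U_{a_1/k}\otimes U_{a_2/h}$. Move the average over $a_2$ outside the norm and discard the unitary factor $U_{a_2/h}$. Then square, and extend the average to all $a_2\in\Z_h$, which costs a factor $h/\varphi(h)\leq2$. On expanding the square, the average over $a_2$ detects the congruence $n(x)\equiv n(x')\pmod h$. The result is
\begin{equation}\label{expanded}
\delta^2N^{-4}\ll\E_{q=kh}\sum_{\substack{x\equiv x'\ (h)\\ n(x)\equiv n(x')\ (h)}}g(x)\overline{g(x')}\,\langle\tau_x,\tau_{x'}\rangle ,
\end{equation}
where $\tau_x(y)=k^{-2}\,\E^*_{a\,(k)}e(a(n(x)-|x-y|^2)/k)$ is a vector of norm at most $1$ in $\ell^2(\Z_k^4)$.

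We claim that the pairs with $\ell\cdot x=\ell\cdot x'$ contribute $O(1/K)$. For each $q$ they contribute $\sum_{\mathcal C}\|\sum_{x\in\mathcal C}g(x)\tau_x\|_2^2$, where $\mathcal C$ runs over the classes of points of $X$ with given $\ell\cdot x$ and given $(x,n(x))$ modulo $h$. The points of one class are distinct modulo $k$, and after a translation they lie in $\ell^\perp\subset\Z_k^4$. Since $0<|\ell|^2<k$, the quadratic form is nondegenerate on $\ell^\perp$, and each $y$ is uniquely of the form $y'+s\ell$ with $y'\in\ell^\perp$. We have
\[
\sum_{x\in\mathcal C}g(x)\tau_x(y'+s\ell)=k^{-1/2}\,\E^*_{a\,(k)}e(-a|\ell|^2s^2/k)\,g_a(y'),
\]
where
\[
g_a(y')=k^{-3/2}\sum_{x\in\mathcal C}g(x)\,e(a(n(x)-|x-y'|^2)/k).
\]
By nondegeneracy, $g_a$ has norm $\|g1_{\mathcal C}\|_2$ as a function on $\ell^\perp$. The map $s\mapsto|\ell|^2s^2$ is at most two-to-one, so Parseval's identity on $\Z_k$ gives
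\[
\Bigl\|\sum_{x\in\mathcal C}g(x)\tau_x\Bigr\|_2^2\leq\frac2{(k-1)^2}\sum_{a\neq0}\|g_a\|_2^2=\frac2{k-1}\|g1_{\mathcal C}\|_2^2 .
\]
Summing over $\mathcal C$ proves the claim.

As $K=N^5$ and $N$ is large compared with $\delta^{-2}$, these pairs may be deleted from \eqref{expanded}. The remaining pairs have $x'=x+hv$ with $\ell\cdot v\neq0$ and $|v|\ll K$. There are $\lessapprox1$ choices of $(k,v)$, and one of them satisfies \eqref{keyeq}. We take $W(x,x')=\langle\tau_x,\tau_{x'}\rangle$, with $\lambda_h=R\varphi(kh)/\Lambda\leq1$ if $kh\in\cQ$ and $\lambda_h=0$ otherwise.
\end{proof}

\subsection{The squared radius is a quadratic polynomial}

For each $x\in X_0$ choose $n(x)\sim R^2$ with $|u(x,n(x))|>\alpha\geq\eps|X_0|^{-1/2}$. We exploit the congruences in \eqref{keyeq} through the next lemma, which is proved at the end of the paper.

\begin{lem}\label{line}
Let $A\subset[-R,R]\cap\Z$ and $n:A\to[0,4R^2]\cap\Z$. Suppose that $s-s'$ divides $n(s)-n(s')$ for $\gtrapprox R^2$ pairs of distinct $s,s'\in A$. Then $n$ agrees with a polynomial of degree at most $2$ at $\gtrapprox R$ points of $A$.
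\end{lem}

We construct sets $X_0\supset X_1\supset\dots\supset X_4$ and linearly independent $v_1,\dots,v_4\in\Z^4$ with $|v_j|\lessapprox1$, such that for $1\leq j\leq4$:
\begin{enumerate}
\item[(i)] $|X_j|\gtrapprox|X_0|$;
\item[(ii)] $X_j$ meets $\lessapprox|X_0|/R$ of the lines $x+\Z v_j$;
\item[(iii)] on the intersection of $X_j$ with each such line, $n$ is a polynomial of degree at most $2$.
\end{enumerate}

Suppose that $X_j$ has been found for some $j\leq3$. Choose an integer vector $\ell$ with $0<|\ell|\lessapprox1$ orthogonal to $v_1,\dots,v_j$. Apply Lemma \ref{key} on $X_j$ with $g(x)=|X_j|^{-1/2}u(x,n(x))/|u(x,n(x))|$. This gives a vector $v=v_{j+1}$ independent of the earlier ones. For some $\delta\gtrapprox1$, it also gives at least $\delta R|X_j|$ pairs $x,x+hv\in X_j$ with $1\leq h\leq R$ and $h\mid n(x+hv)-n(x)$.

A line $x+\Z v$ that contains $m\geq1$ points of $X_j$ carries at most $m^2\leq Rm$ of these pairs. Call it rich if it carries at least $\delta Rm/2$. The rich lines carry at least $\delta R|X_j|/2$ pairs in total, so they contain at least $\delta|X_j|/2$ points. Each rich line has $m\geq\delta R/2$. Hence there are at most $2|X_j|/(\delta R)$ of them, and each carries $\gtrapprox R^2$ pairs. Apply Lemma \ref{line} on every rich line, and let $X_{j+1}$ be the union of the resulting sets. This completes the construction.

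The lattice generated by $v_1,\dots,v_4$ has index $\lessapprox1$. So there is $x_*\in X_4$ for which the set $S=\{s\in\Z^4:x_*+\sum s_iv_i\in X_4\}$ has $|S|\gtrapprox|X_0|$. The Loomis--Whitney inequality bounds $|S|^3$ by the product of the sizes of the four projections of $S$ along the coordinate axes. By (ii) we get $|X_0|^3\lessapprox(|X_0|/R)^4$. This proves the first half of \eqref{goal}.

Thus $S$ has density $\gtrapprox1$ in a cube of side $\lessapprox R$ centred at $0$. We regard $n$ as a function on $S$. Suppose that a set has density $\rho$ in a product of four intervals, and that $t$ points are chosen independently and uniformly from each interval. By four applications of H\"older's inequality, the resulting grid lies in the set with probability at least $\rho^{t^4}$.

Apply this to $S$ with $t=4$, and discard the choices in which two points from one interval are within $\eps^CR$ of each other, for a large $C$. We find three-element sets $Z_1,\dots,Z_4$ with gaps $\gtrapprox R$, and a set $S'$ of $\gtrapprox R^4$ points $s$, such that $\prod_i(Z_i\cup\{s_i\})\subset S$ for all $s\in S'$. Let $P$ be the polynomial of degree at most $2$ in each variable that interpolates $n$ on $\prod_iZ_i$. Using (iii) in one variable at a time, we see that $n=P$ on $S'$. By Lagrange's formula, the coefficients of the monomials of total degree $j$ in $P$ are $\lessapprox R^{2-j}$.

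Next, $S'$ has density $\gtrapprox1$ in some cube of any given side at most $R$, with a bound independent of the side. Take the side to be a large power of $1/\eps$ and use $t=3$. We find a nondegenerate $3\times3\times3\times3$ grid in $S'$ of diameter $\lessapprox1$. Since $P$ takes integer values there, Lagrange's formula shows that its coefficients are rational with a common denominator $\lessapprox1$. Those of degree $j\geq3$ must therefore vanish.

Returning to the variable $x$, we have a set $X_5\subset X_0$ with $|X_5|\gtrapprox R^4$ on which $n$ agrees with a polynomial
\begin{equation}\label{Qdef}
Q(x)=|x|^2-x\cdot Mx-2b\cdot x-c .
\end{equation}
Here $M$ is symmetric, and there is a positive integer $D\lessapprox1$ such that $DM$, $Db$ and $Dc$ have integer entries of size $R^{O(1)}$. Moreover $|\nabla Q|\lessapprox R$ on $[-2R,2R]^4$.

\subsection{A large Fourier coefficient}

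Choose an integer $m\gtrapprox R$ such that $Dm\leq R$, and such that $Q$ varies by at most $R^2$ on $x+[-Dm,Dm]^4$ for every $x\in X_5$. By pigeonholing, there is $x_0\in X_5$ such that $X_5$ contains $\gtrapprox R^4$ points $x_0+Dz$ with $z\in\Z^4$ and $|z|_\infty\leq m/2$. Define
\[
\phi(x_0+Dz)=\prod_{i=1}^4\max(0,1-|z_i|/m),
\]
and let $\phi=0$ off $x_0+D\Z^4$. The support of $\phi$ lies in $B$, and on it $Q$ takes integer values in $[0,5R^2]$. Since $|\widehat\phi(\xi)|$ is a product of Fej\'er kernels of order $m$ evaluated at $D\xi_i$,
\begin{equation}\label{fejer}
\int_{\T^4}|\widehat\phi|=1,\qquad\text{and}\qquad q^{-4}\sum_{\zeta\in\Z_q^4}|\widehat\phi(\xi+\zeta/q)|=1\quad\text{if }q>R,\ (q,D)=1 .
\end{equation}
Put $w(x)=\phi(x)u(x,Q(x))$. Then $\|w\|_2^2\gtrapprox R^4\alpha^2\geq\eps^2$.

\begin{lem}\label{coefficient}
There is $\xi\in\T^4$ with $|\widehat w(\xi)|\gtrapprox R^2$.
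\end{lem}

\begin{proof}
We construct new independent vectors $v_1,\dots,v_4\in\Z^4$ with $|v_i|\lessapprox1$, and sets $\Sigma_i\subset\T$ of measure $\lessapprox1/R$, such that
\[
\int_{\Xi_j}|\widehat w|^2\gtrapprox1,\qquad\text{where }\Xi_j=\{\xi\in\T^4:v_i\cdot\xi\in\Sigma_i\text{ for all }i\leq j\}.
\]
This suffices: the map $\xi\mapsto(v_i\cdot\xi)_{i\leq4}$ preserves Haar measure on $\T^4$, so $|\Xi_4|\lessapprox R^{-4}$.

The bound holds for $j=0$. Given $\Xi_j$ with $j\leq3$, let $g$ be the unit vector whose Fourier transform is a positive multiple of $\widehat w1_{\Xi_j}$. Then $\langle w,g\rangle\gtrapprox1$. Apply Lemma \ref{key} to $\phi g$, with $n=Q$ on the support of $\phi$ and with $\ell$ orthogonal to $v_1,\dots,v_j$. Let $v=v_{j+1}$ be the resulting vector.

The quotient $(Q(x+hv)-Q(x))/h$ is a polynomial in $(x,h)$ with coefficients in $D^{-1}\Z$. So both the divisibility condition and the factor $W$ in \eqref{keyeq} depend only on $(x,h)$ modulo $kD$. We remove them by restricting to one residue class $(x_1,h_1)$. By \eqref{fejer} and Fourier inversion, the function $\phi(x)\phi(x+hv)1_{x\equiv x_1\,(kD)}$ is an integral of characters $e(\zeta\cdot x+\beta h)$ against a measure of total variation at most $1$. Select one character and apply Cauchy--Schwarz in $x$. We obtain complex weights $|\lambda'_h|\leq1$ and $\delta\gtrapprox1$ with $\|\sum_{h\leq R}\lambda'_h\,g(\cdot+hv)\|_2\geq\delta R$. In other words,
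\[
\int_{\T^4}|\widehat g(\xi)|^2\,|\Upsilon(v\cdot\xi)|^2\,d\xi\geq\delta^2R^2,\qquad \Upsilon(t)=\sum_{1\leq h\leq R}\lambda'_h\,e(ht).
\]
The set $\Sigma_{j+1}=\{|\Upsilon|\geq\delta R/2\}$ has measure at most $4/(\delta^2R)$ by Parseval. Since $|\Upsilon|\leq R$, we have $\int_{\Xi_{j+1}}|\widehat g|^2\geq3\delta^2/4$, which completes the inductive step.
\end{proof}

\subsection{Conclusion of the proof}

Fix $\xi$ as in Lemma \ref{coefficient}, and let $\cQ$ be any $N$-good set with $N>D$. By Lemma \ref{jutila} and the bound $\|\phi\|_2\ll R^2$,
\begin{equation}\label{what}
\widehat w(\xi)=\E_q\,\mathcal S_q(F)+O(R^2N^{-\kappa/3}),
\end{equation}
where
\[
\mathcal S_q(F)=R^{-2}\sum_{x,y}\phi(x)e(-\xi\cdot x)F(y)\,\E^*_{a\,(q)}e\bigl(a(|x-y|^2-Q(x))/q\bigr).
\]
Since $(q,2D)=1$, we can reduce $M$, $b$ and $c$ modulo $q$. Expand $\phi(x)e(-\xi\cdot x)$ in the characters of $\Z_q^4$. By \eqref{fejer},
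\begin{equation}\label{complete}
|\mathcal S_q(F)|\ll N^4R^2\max_{\zeta\in\Z_q^4}\Bigl|\sum_yF(y)\gamma_\zeta(y)\Bigr| ,
\end{equation}
where $\gamma_\zeta=\E^*_{a\,(q)}\gamma_{a,\zeta}$ and
\[
\gamma_{a,\zeta}(y)=q^{-4}\sum_{x\in\Z_q^4}e\Bigl(\frac{a(x\cdot Mx-2x\cdot(y-b)+|y|^2+c)+\zeta\cdot x}q\Bigr).
\]
The same bound holds with $F$ replaced by its restriction to any set.

\emph{The case $M=0$.} Take $\cQ=\cQ_N$, with $N\lessapprox1$ so large that the error in \eqref{what} is at most $|\widehat w(\xi)|/2$. Each $\gamma_{a,\zeta}$ is supported at a single point of $\Z_q^4$, where it has modulus $1$. Hence $|\widehat w(\xi)|\ll N^4R^2\|F\|_\infty$, and so $\|F\|_\infty\gtrapprox1$. Since $\|P_R*f\|_\infty\leq\|P_R\|_2\ll R^{-1}$, the second half of \eqref{goal} follows.

\emph{The case $M\neq0$.} We show that this case cannot occur. Let $\rho\geq1$ be the rank of $M$, and put $\Delta(z)=|b+Mz|^2+c-z\cdot Mz$. Then
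\begin{equation}\label{square}
|x-y|^2-Q(x)=(x-z)\cdot M(x-z)+\Delta(z)\qquad\text{if }y=b+Mz .
\end{equation}
Take $N=R^{1/100}$. Let $\cQ$ be the set of primes $q\in(NR,2NR]$ such that $M$ has rank $\rho$ modulo $q$, and such that the polynomial $\Delta$, if nonzero, stays nonzero modulo $q$. Only $O(1)$ primes are excluded, so $\cQ$ is $N$-good.

Work over the field $\Z_q$. The Gauss sum $\gamma_{a,\zeta}(y)$ has modulus $q^{-\rho/2}$ if $2a(y-b)-\zeta\in\im M$, and vanishes otherwise. In particular $\|\gamma_{a,\zeta}\|_2=1$. If $\zeta\notin\im M$, the supports for different $a$ are disjoint, and $\|\gamma_\zeta\|_2=(q-1)^{-1/2}$.

If $\zeta=Mz_0$, then $\gamma_\zeta$ is supported on $b+\im M$. Completing the square in \eqref{square} gives
\[
|\gamma_\zeta(b+Mz)|=q^{-\rho/2}\,\Bigl|\E^*_{a\,(q)}\Bigl(\frac aq\Bigr)^{\rho}e\Bigl(\frac{a\Delta(z)-\overline{4a}\;z_0\cdot Mz_0}q\Bigr)\Bigr| ,
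\]
where $(\frac aq)$ is the Legendre symbol and the bar denotes inversion modulo $q$. By the classical bounds for Kloosterman and Sali\'e sums \cite[Chapters 11 and 12]{IK}, the average over $a$ is $O(q^{-1/2})$ unless $\rho$ is even and $\Delta(z)=0$. A nonzero polynomial of degree at most $2$ vanishes on a proportion at most $2/q$ of $\Z_q^4$. So if $\rho$ is odd, or if $\Delta$ is not the zero polynomial, then $\|\gamma_\zeta\|_2\ll q^{-1/2}$ for all $\zeta$. In that case \eqref{complete} gives $|\mathcal S_q(F)|\ll N^4R^{3/2}$.

Suppose now that $\rho$ is even and $\Delta$ is the zero polynomial over $\Q$. Then $M^2=M$, $Mb=0$ and $c=-|b|^2$. Thus $M$ is an orthogonal projection and $Q(x)=|(I-M)x-b|^2$. Since $Q\sim R^2$ on $X_5$, we must have $\rho=2$ and $|b|\ll R$. Let $V$ be the real plane $(I-M)y=b$.

If a point $y$ of the support of $F$ lies in $b+\im M$ modulo $q$, then the integer vector $D((I-M)y-b)$ is divisible by $q$. Its length is $O(DR)$, which is less than $q$, so $y\in V$. The preceding argument therefore gives $|\mathcal S_q(F1_{V^c})|\ll N^4R^{3/2}$.

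We estimate the remaining part directly. A plane contains $O(R^2)$ lattice points of $[-5R,5R]^4$, so $\|F1_V\|_1\ll R$. For $y\in V$ we have $|x-y|^2-Q(x)=|M(x-y)|^2$, which vanishes for $O(R^2)$ points $x\in B$. If $0<|z|\leq201R^2$, then at most one $q\in\cQ$ divides $z$, whence $|\nu(z)|\ll NR/\Lambda\ll(NR)^{-1}\log^3N$. Consequently
\[
|\E_q\,\mathcal S_q(F1_V)|\leq R^{-2}\sum_{y\in V}|F(y)|\sum_x\phi(x)\,|\nu(|x-y|^2-Q(x))|\ll R+R^2N^{-1}\log^3N .
\]

In every case with $M\neq0$, equation \eqref{what} now gives $|\widehat w(\xi)|\ll R^{2-\kappa/300}$. This contradicts Lemma \ref{coefficient} when $C_0$ is large. Hence $M=0$, which proves \eqref{goal} and Proposition \ref{Prop2}.\qed

It remains to prove Lemma \ref{line}. We construct an auxiliary polynomial, in the spirit of the work of Helfgott and Venkatesh \cite{HV} and Walsh \cite{W} on ill-distributed sets, and then study its zero set on short arcs, following Bombieri and Pila \cite{BP}.

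\begin{proof}[Proof of Lemma \ref{line}]
By H\"older's inequality there are $\gtrapprox R^{451}$ tuples $(s,s_1,\dots,s_{450})$ of elements of $A$ such that each $d_i=s-s_i$ is nonzero and divides $n(s)-n(s_i)$. Only $O(R^{451-1/900})$ of them have some $|d_i|<R^{3/4}$, or some $(d_i,d_j)>R^{1/900}$ with $i\neq j$. For the others,
\[
\operatorname{lcm}(d_1,\dots,d_{450})\geq\prod_i|d_i|\Big/\prod_{i<j}(d_i,d_j)\geq R^{225}.
\]
Fix $s_1,\dots,s_{450}$ for which the set $A'$ of remaining values of $s$ has $|A'|\gtrapprox R$.

The $900$ monomials $s^iz^j$ with $0\leq i,j<30$ are $O(R^{87})$ on the graph of $n$. Siegel's lemma states that $450$ homogeneous linear equations in $900$ unknowns, with integer coefficients of size at most $T$, have a nonzero integer solution of size $O(T)$. So some nonzero integer combination $\mathcal P(s,z)$ of these monomials, with coefficients $O(R^{87})$, vanishes at every $(s_i,n(s_i))$. For $s\in A'$ the integer $\mathcal P(s,n(s))$ is divisible by every $d_i$ and is $O(R^{174})$. It is therefore zero. Some factor $\mathcal P_0$ of $\mathcal P$, irreducible over $\R$, vanishes at $(s,n(s))$ for all $s$ in a set $A''$ with $|A''|\gtrapprox R$. In particular $|A''|\geq R^{0.99}$, and $\mathcal P_0$ involves $z$.

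Cut $[-R,R]$ at the abscissas of those points of the curve $\mathcal P_0=0$ where $\partial_z\mathcal P_0=0$, where $z=\pm5R^2$, or where the implicit derivative $d^3z/ds^3$ equals $\pm R^{-1/2}$. We omit the last condition if it holds identically. By B\'ezout's theorem there are $O(1)$ cuts. So all but $O(1)$ of our points lie on $O(1)$ smooth arcs $z=z(s)$ with $|z|<5R^2$, on each of which either $|z'''|\geq R^{-1/2}$ throughout or $|z'''|\leq R^{-1/2}$ throughout.

Taking a third difference shows that an arc of the first kind lies over an interval of length $O(R^{5/6})$. Hence an arc of the second kind contains $\gg R^{0.99}$ of our points, and $\gg R^{0.04}$ of these lie over an interval of length $R^{1/20}$. The third divided difference of $n$ at any four of them has size at most $R^{-1/2}$, and it is a rational number with denominator at most $R^{6/20}$. So it vanishes, and these points lie on the graph of a polynomial $P_1$ of degree at most $2$. The polynomial $\mathcal P_0(s,P_1(s))$ has bounded degree and $\gg R^{0.04}$ roots, so it is identically zero. By irreducibility, $\mathcal P_0$ is a constant multiple of $z-P_1(s)$. Thus $n=P_1$ on all of $A''$.
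\end{proof}

\end{document}
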